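\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ch}{\mathrm{Ch}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

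\title{Character varieties and the Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Miyanishi's generalized Jacobian problem for the $\SL_2$-character varieties of surfaces, in all dimensions at least four. More strongly, we prove that every dominant endomorphism of such a variety is an automorphism, for any genus and any boundary traces. The proof identifies the poles of the Goldman volume form with measured laminations, and uses this to turn a dominant morphism into an embedding of curve complexes. We deduce that every injective endomorphism of the skein algebra of a closed surface of genus at least two is an automorphism, when the quantum parameter is transcendental or a root of unity of odd order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The $\SL_2$-character varieties of a surface are affine varieties parametrizing rank two local systems with prescribed traces along the boundary. They carry a symplectic form and an action of the mapping class group. In this paper we determine their dominant endomorphisms, which include all \'etale endomorphisms.

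We show that, in dimension at least four, these endomorphisms are invertible. The reason is that a dominant endomorphism preserves the volume form up to a constant, and so acts on its poles at infinity. These poles are weighted multicurves on the surface. The question thus becomes one about the curve complex, where a rigidity theorem is available.

Finally, we consider skein algebras, which quantize character varieties. At a root of unity of odd order, the center of the skein algebra is the ring of functions on the character variety. This allows us to prove a noncommutative version of our result.

\subsection{Character varieties}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $n\geq 0$ boundary components, and set
\[ N:=3g-3+n\,. \]
For $k=(k_1,\dots,k_n)\in\CC^n$, the \emph{character variety}
\[ X_k(\Sigma)\subset \mathrm{Hom}(\pi_1(\Sigma),\SL_2(\CC))/\!\!/\SL_2(\CC) \]
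is the reduced closed subvariety on which the holonomy around the $j$-th boundary component has trace $k_j$ for all $j$. When $N\geq 1$, it is an irreducible affine variety of dimension $2N$. It is smooth if $n\geq1$ and $k$ is general, and singular if $\Sigma$ is closed. Every closed curve $\gamma$ on $\Sigma$ defines a regular function $t_\gamma$ on $X_k(\Sigma)$, the trace of the holonomy along $\gamma$.

\subsection{Character varieties and the Jacobian problem}

\subsubsection{The Jacobian problem}
Miyanishi \cite{Miy} asked whether an \'etale endomorphism of a given algebraic variety is necessarily finite. For affine space, this is the Jacobian conjecture. The answer depends on the variety. It is positive for curves and for varieties of log general type, and negative for many affine surfaces -- see \cite{DP} and the references there. By the recent example of Alp\"oge, it is also negative for $\CC^d$ with $d\geq3$ -- see \cite{Gao}.

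\subsubsection{The two-dimensional case}
When $N=1$, the character varieties are affine cubic surfaces of Markov type. Abboud proved that the dominant endomorphisms of the smooth ones are automorphisms \cite[Theorem B]{Abb}. As he observes, this fails for the Cayley cubic
\[ x^2+y^2+z^2=xyz+4\,, \]
which is the quotient of $(\CC^\star)^2$ by inversion and inherits all monomial endomorphisms.

\subsubsection{The higher-dimensional case}
Our main result, Theorem \ref{thm_main}, says that there is no exception in higher dimension, smooth or singular.

\begin{mainthm}\label{thm_A}
Assume that $N\geq2$. Then, for every $k\in\CC^n$, every dominant endomorphism of $X_k(\Sigma)$ is an automorphism. In particular, every \'etale endomorphism of $X_k(\Sigma)$ is an automorphism.
\end{mainthm}

The argument also applies to morphisms between different character varieties. In Theorem \ref{thm_morphisms}, we obtain:

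\begin{mainthm}\label{thm_B}
Let $X_k(\Sigma)$ and $X_{k'}(\Sigma')$ be character varieties of the same dimension $2N$. Assume that $N\geq4$, or that $N=3$ and the two surfaces are homeomorphic. Then every dominant morphism $f:X_{k'}(\Sigma')\to X_k(\Sigma)$ is an isomorphism, and there is a homeomorphism $h:\Sigma\to\Sigma'$ such that
\[ f^\star t_\gamma=\pm\, t_{h(\gamma)} \]
for every essential simple closed curve $\gamma$.
\end{mainthm}

The proofs have three steps. In Theorem \ref{thm_monomial}, we show that every monomial valuation in complex Fenchel--Nielsen coordinates comes from a measured lamination. This describes all poles of the volume form. In Theorem \ref{thm_curve_map}, we use these poles to attach to $f$ an injective map on curves which preserves disjointness. By a theorem of Shackleton \cite{Sha}, we may then assume that $f^\star t_\gamma$ is a polynomial in $t_\gamma$ for all $\gamma$. In Theorem \ref{thm_linear}, the trace identities force these polynomials to be linear. It is this last step which fails for the Cayley cubic, where Chebyshev polynomials occur.

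\subsection{Skein algebras and the Dixmier problem}

The noncommutative counterpart of the Jacobian conjecture is Dixmier's question of whether the endomorphisms of a Weyl algebra, which are automatically injective, are surjective. For character varieties, the role of the Weyl algebra is played by the Kauffman bracket skein algebra $S_q(\Sigma)$, with $q\in\CC^\star$. In Theorem \ref{thm_skein}, we prove:

\begin{mainthm}\label{thm_C}
Let $\Sigma$ be closed of genus at least two, and let $q$ be transcendental or a root of unity of odd order. Then every injective $\CC$-algebra endomorphism of $S_q(\Sigma)$ is an automorphism.
\end{mainthm}

\subsection{Related works}

Besides \cite{Abb}, the closest work is that of March\'e--Simon \cite{MS1}, who determined the automorphism group of the character variety of a closed surface. We take from them the valuations attached to laminations, and the strategy of passing from valuations to the curve complex. Their characterization of these valuations is designed to be invariant under automorphisms. For us invertibility is the conclusion, so we need a characterization which is stable under finite field extensions, and we obtain it from the volume form. The estimate \eqref{eq_bracket} is a special case, for closed surfaces, of their estimate for the Goldman bracket \cite{MS2}.

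The use of the poles of a volume form to tropicalize a variety is standard in mirror symmetry \cite{GHK}. Fock--Goncharov identified tropical points with laminations for the cluster varieties of punctured surfaces \cite{FG}, and Whang constructed log Calabi--Yau compactifications of $X_k(\Sigma)$ for $n\geq1$ \cite{Wha}. The leading term computation in Lemma \ref{lem_top} follows Charles--March\'e \cite{CM}, and similar formulas are known for skein algebras \cite{FKL,PS}. We include proofs in order to cover all boundary traces. The idea of studying a noncommutative endomorphism through the center of a specialization is due to Tsuchimoto \cite{Tsu} and Belov-Kanel--Kontsevich \cite{BK}.

\section{Curves, laminations, and trace functions}\label{sec_background}

This section collects the facts about surfaces and their character varieties that we need. From now on, all surfaces satisfy $N\geq2$.

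\subsection{Curves and laminations}

A \emph{curve} is an isotopy class of simple closed curves on $\Sigma$ which are neither contractible nor parallel to the boundary. We write $\cC(\Sigma)$ for the set of curves and $i(-,-)$ for the geometric intersection number. Two curves are \emph{disjoint} if their intersection number is zero, so that a curve is disjoint from itself. A \emph{multicurve} is a finite, possibly empty, union of disjoint curves, with repetitions allowed. We denote by $\ML$ the space of measured laminations with compact support in the interior of $\Sigma$, including the zero lamination. We use the following standard facts \cite{FLP,PH}.

\begin{itemize}
\item[(L1)] The space $\ML$ is homeomorphic to $\RR^{2N}$, and $\lambda\mapsto(i(\lambda,\gamma))_\gamma$ embeds it as a closed subset of $\RR^{\cC(\Sigma)}$. Weighted curves are dense in $\ML$. If all $i(\lambda,\gamma)$ are rational, then $\lambda$ is a weighted multicurve.

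\item[(L2)] Given a pants decomposition $\gamma_1,\dots,\gamma_N$, a multicurve $\alpha$ is determined by its Dehn--Thurston coordinates $(m,\tau)\in\ZZ_{\geq0}^N\times\ZZ^N$, where $m_j=i(\alpha,\gamma_j)$. In each pair of pants, $\alpha$ consists of standard arcs, of finitely many types, determined by $m$. In an annulus around $\gamma_j$, it consists of $m_j$ strands with total winding number $\tau_j$ if $m_j>0$, and of $\tau_j\geq0$ copies of $\gamma_j$ if $m_j=0$.

\item[(L3)] There is a finite set of curves $\mathcal{F}$ such that $\ell(\alpha):=\sum_{\beta\in\mathcal{F}}i(\beta,\alpha)$ is comparable to the norm of $(m,\tau)$. In particular, only finitely many multicurves have bounded $\ell$.
\end{itemize}

Let $\alpha$ and $\beta$ be multicurves in minimal position. A \emph{smoothing} of $\alpha\cup\beta$ is a multicurve $\eta$ obtained by resolving all crossings and deleting the contractible and boundary-parallel components. Taking geodesic representatives, we see that
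\begin{equation}\label{eq_smoothing}
i(\lambda,\eta)\leq i(\lambda,\alpha)+i(\lambda,\beta)\qquad\text{for all }\lambda\in\ML\,.
\end{equation}

We call a map $\cC(\Sigma)\to\cC(\Sigma')$ an \emph{embedding} if it is injective and sends disjoint curves to disjoint curves. The rigidity result that we need is the following.

\begin{theorem}[Shackleton \cite{Sha}, Luo \cite{Luo}]\label{thm_shackleton}
Let $\Sigma$ and $\Sigma'$ have the same value of $N\geq2$, and let $\sigma:\cC(\Sigma)\to\cC(\Sigma')$ be an embedding.
\begin{itemize}
\item[i)] If $N\geq4$, or if $\Sigma$ and $\Sigma'$ are homeomorphic and are not two-holed tori, then $\sigma$ is induced by a homeomorphism.
\item[ii)] If $\Sigma=\Sigma'$, then a positive power of $\sigma$ is induced by a homeomorphism preserving each boundary component.
\end{itemize}
\end{theorem}

Part i) is contained in the main theorem of \cite{Sha}, and implies ii) except for the two-holed torus. By \cite{Luo}, the curve complex of the two-holed torus is isomorphic to that of the five-holed sphere, and its homeomorphisms induce a finite index subgroup of the automorphism group of this complex. This gives ii) in the remaining case.

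\subsection{Trace functions}

Write $X=X_k(\Sigma)$ and $A=\CC[X]$. For a finite collection $\alpha$ of closed loops, let $t_\alpha\in A$ be the product of their trace functions. The algebra $A$ is generated by trace functions. The identity
\[ \tr(MM')+\tr(M^{-1}M')=\tr(M)\tr(M') \]
in $\SL_2$ expresses the trace function of a diagram in terms of the two resolutions of any crossing. Hence $A$ is spanned by the functions $t_\alpha$ with $\alpha$ a multicurve. We will use two classical relations -- see \cite{Gol3}.

\begin{example}\label{ex_torus}
In a one-holed torus, take two curves meeting once, with traces $x$ and $y$. The two resolutions of the crossing are curves, with traces $z$ and $z'$ satisfying
\begin{equation}\label{eq_torus}
z+z'=xy\,.
\end{equation}
The boundary trace is $x^2+y^2+z^2-xyz-2$.
\end{example}

\begin{example}\label{ex_sphere}
In a four-holed sphere, take two curves meeting twice, with traces $x$ and $y$. Two of the resolutions of their union are curves, with traces $z$ and $z'$. Let $a,b,c,u$ be the boundary traces, labeled so that these last two curves separate $a,c$ from $b,u$, and the curve of $x$ separates $a,b$ from $c,u$. Then
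\begin{align}
z+z'&=ac+bu-xy\,,\label{eq_sum}\\
zz'&=x^2+y^2-(ab+cu)x-(au+bc)y+a^2+b^2+c^2+u^2+abcu-4\,.\label{eq_product}
\end{align}
\end{example}

In both examples, the same relations hold after permuting the roles of $x,y,z$.

\subsection{The Goldman form}\label{sec_goldman}

Irreducible local systems with fixed boundary conjugacy classes, $n'$ of which are not central, form a smooth variety of dimension $6g-6+2n'$ with an algebraic symplectic form \cite{Gol1,GHJW}. In particular, the open subset $X^\circ\subset X$ of irreducible local systems with no central boundary holonomy is smooth and carries a symplectic form $\omega$. We set
\[ \Omega:=\omega^N\,. \]
The reducible locus has dimension at most $2g$, and $2g\leq 2N-2$ because $N\geq2$. Therefore
\begin{equation}\label{eq_codim}
\dim(X\setminus X^\circ)\leq 2N-2\,.
\end{equation}

Given a curve $\gamma$, one can deform a local system $\rho$ by cutting it along $\gamma$ and regluing with $\exp\big(s(\rho(\gamma)-\rho(\gamma)^{-1})\big)$, for $s\in\CC$. Let $\delta_\gamma$ be the resulting vector field. By Goldman's theorem \cite{Gol2}, $\delta_\gamma$ is a nonzero constant multiple of the Hamiltonian vector field of $t_\gamma$. Differentiating the holonomy along a curve $\alpha$ gives
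\begin{equation}\label{eq_twist}
\delta_\gamma t_\alpha=\sum_{p\in\alpha\cap\gamma}\pm\big(t_{\alpha_p\gamma}-t_{\alpha_p\gamma^{-1}}\big)\,,
\end{equation}
where $\alpha_p\gamma^{\pm1}$ are the two loops obtained by resolving $\alpha\cup\gamma$ at $p$. Thus $\delta_\gamma t_\alpha$ is a linear combination of trace functions of smoothings of $\alpha\cup\gamma$.

\section{Laminations and poles of the volume form}\label{sec_poles}

In \S\ref{sec_FN}, we expand trace functions in Fenchel--Nielsen coordinates. In \S\ref{sec_valuations}, we compare monomial valuations in these coordinates with laminations. The poles of $\Omega$ are then described in \S\ref{sec_polar}.

\subsection{Fenchel--Nielsen coordinates}\label{sec_FN}

Fix a pants decomposition $\gamma_1,\dots,\gamma_N$, and for $x\in(\CC^\star)^N$ prescribe the trace $x_j+x_j^{-1}$ along $\gamma_j$. A local system on a pair of pants with boundary traces $a,b,c$ is irreducible if and only if $a^2+b^2+c^2-abc\neq4$, and it is then determined by $a,b,c$. For general $x$, this inequality holds on every pair of pants. Indeed, it could only fail identically if two boundary curves were glued together and the third had constant trace $2$, which would force $N=1$.

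Choose models for these local systems depending rationally on $x$. On the left and right sides of each $\gamma_j$, choose bases $(e_+^l,e_-^l)$ and $(e_+^r,e_-^r)$ of determinant one, also rational in $x$, in which the holonomy is $\mathrm{diag}(x_j,x_j^{-1})$. Let $B\subset(\CC^\star\setminus\{\pm1\})^N$ be a dense open set, stable under each inversion $x_j\mapsto x_j^{-1}$, over which all these choices are defined and the local systems are irreducible. Gluing by $e_\pm^l\mapsto y_j^{\pm1}e_\pm^r$ defines a morphism
\[ \Psi:B\times(\CC^\star)^N\longrightarrow X\,,\qquad\text{and so}\qquad \Psi^\star:A\longrightarrow\CC(x)[y^{\pm1}]\,. \]

\begin{lemma}\label{lem_top}
Let $\alpha$ be a multicurve with coordinates $(m,\tau)$. Then $\Psi^\star t_\alpha$ has degree at most $m_j$ in $y_j$. For suitable orientations of the $\gamma_j$, the coefficient of $y^m$ is
\[ \pm\, c_m(x)\prod_{m_j>0}x_j^{\tau_j}\prod_{m_j=0}(x_j+x_j^{-1})^{\tau_j}\,, \]
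where $c_m$ depends only on $m$, and is a product of $m_1+\dots+m_N$ factors taken from a fixed finite set of nonzero rational functions.
\end{lemma}

\begin{proof}
Parallel transport along a strand which crosses $\gamma_j$ from left to right with winding number $r$ is $e_\pm^l\mapsto(y_jx_j^r)^{\pm1}e^r_\pm$. This gives the degree bound. The terms of degree one in $y_j$ of this map and of its inverse are
\[ e\longmapsto y_jx_j^r\det(e,e^l_-)\,e^r_+\qquad\text{and}\qquad e\longmapsto -y_jx_j^r\det(e,e^r_+)\,e^l_-\,. \]
So, in either direction, the strand contributes a factor $\pm y_jx_j^r$ to the top term, and places the vectors $e^l_-$ and $e^r_+$ at the ends of the two adjacent arcs. Each arc then contributes the determinant of the vectors at its two ends, compared by parallel transport. Let $c_m$ be the product of these determinants.

It remains to see that none of them vanishes. If an arc joins two different boundary circles of a pair of pants, these two circles, connected by the arc, generate its fundamental group. If an arc joins a circle to itself, the group is generated by this circle and the loop obtained by closing up the arc. In both cases, a vanishing determinant would give a common eigenvector of two generators, contradicting irreducibility.
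\end{proof}

For $0\neq h\in\CC(x,y)$, let $\nu(h)\in\ZZ^{2N}$ be its leading exponent for the lexicographic order
\[ y_1\gg\dots\gg y_N\gg x_1\gg\dots\gg x_N\gg1\,, \]
and put $\nu(\alpha):=\nu(\Psi^\star t_\alpha)$. By Lemma \ref{lem_top} and (L3), we have
\begin{equation}\label{eq_nu}
\nu(\alpha)=(m,\tau)+\nu(c_m)\,,\qquad |\nu(\alpha)|=O(\ell(\alpha))\,.
\end{equation}
Since $c_m$ does not involve $y$, the vectors $\nu(\alpha)$ are pairwise distinct.

\begin{corollary}\label{cor_basis}
The functions $t_\alpha$, for $\alpha$ a multicurve, form a basis of $A$. The map $\Psi^\star$ is injective, and $X$ is irreducible of dimension $2N$. If $\beta_j$ is any curve meeting $\gamma_j$ and no other pants curve, then $t_{\gamma_1},\dots,t_{\gamma_N},t_{\beta_1},\dots,t_{\beta_N}$ are algebraically independent.
\end{corollary}

\begin{proof}
The $t_\alpha$ span $A$, and their images under $\Psi^\star$ have distinct leading exponents. Hence they form a basis and $\Psi^\star$ is injective, so $X$ is irreducible of dimension at most $2N$. The $2N$ vectors $\nu(\gamma_j),\nu(\beta_j)$ are linearly independent by \eqref{eq_nu}, which proves the rest.
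\end{proof}

We now regard the function field $K$ of $X$ as a subfield of $\CC(x,y)$, and set $L:=K(x_1,\dots,x_N)$. Let $D_j:=y_j\,\partial/\partial y_j$. By construction,
\begin{equation}\label{eq_D}
\delta_{\gamma_j}=\pm(x_j-x_j^{-1})D_j\,.
\end{equation}

\begin{lemma}\label{lem_torus}
The extension $L/K$ is Galois with group $(\ZZ/2\ZZ)^N$, acting by inversions of the $x_j$. There is a finite index subgroup $\Lambda\subset\ZZ^N$ such that $L$ is the function field of the torus $T$ whose characters are the $y^ax^b$ with $a\in\Lambda$ and $b\in\ZZ^N$. The form $\Omega$ pulls back to an invariant volume form on $T$.
\end{lemma}

\begin{proof}
The pairs $(\rho,x)\in X\times B$ with $t_{\gamma_j}(\rho)=x_j+x_j^{-1}$ for all $j$ form an \'etale $(\ZZ/2\ZZ)^N$-cover of an open subset of $X$. Every such pair is obtained by gluing, so this cover is the image of $B\times(\CC^\star)^N$, and is irreducible. Its function field is $L$.

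By \eqref{eq_twist} and \eqref{eq_D}, the subring $\CC(x)\cdot A$ of $\CC(x)[y^{\pm1}]$ is stable under all $D_j$. Thus it is spanned over $\CC(x)$ by monomials in $y$. Their exponents generate a group $\Lambda$, which has rank $N$ by Corollary \ref{cor_basis}.

Finally, $dt_{\gamma_j}=(x_j-x_j^{-1})\,d\log x_j$. By Goldman's theorem and \eqref{eq_D}, the contraction of $\omega$ with $D_j$ is a nonzero constant multiple of $d\log x_j$. Contracting $\omega^N$ with $D_1,\dots,D_N$, we find that $\Omega$ is a nonzero constant multiple of $\bigwedge_j d\log y_j\wedge d\log x_j$.
\end{proof}

\subsection{Laminations and monomial valuations}\label{sec_valuations}

In this subsection, valuations are trivial on $\CC$ and are written as degrees:
\[ v(ab)=v(a)+v(b)\,,\qquad v(a+b)\leq\max(v(a),v(b))\,,\qquad v(0)=-\infty\,. \]

\begin{definition}[{\cite{MS1}}]
For $\lambda\in\ML$ and $a=\sum_\alpha a_\alpha t_\alpha\in A$, we set
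\[ v_\lambda(a):=\max\{\,i(\lambda,\alpha)\mid a_\alpha\neq0\,\}\,. \]
\end{definition}

For fixed $a\neq0$, this is a continuous nonnegative function of $\lambda$. By \eqref{eq_smoothing}, \eqref{eq_twist} and the Leibniz rule, we have
\begin{equation}\label{eq_bracket}
v_\lambda(\delta_\gamma a)\leq v_\lambda(a)+i(\lambda,\gamma)\,.
\end{equation}

\begin{lemma}\label{lem_valuation}
For every $\lambda\in\ML$, the function $v_\lambda$ is a valuation on $A$, and so extends to $K$. The valuation $v_{\gamma_1}$ is the degree in $y_1$.
\end{lemma}

\begin{proof}
Since the $\nu(\alpha)$ are distinct, $\nu(a)$ is the largest $\nu(\alpha)$ with $a_\alpha\neq0$. Its first coordinate is therefore $v_{\gamma_1}(a)$. This proves the second statement. Every curve is the first curve of some pants decomposition, so $v_\lambda(ab)=v_\lambda(a)+v_\lambda(b)$ holds for all weighted curves $\lambda$. By density, it holds on $\ML$.
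\end{proof}

For $\mathbf{u}\in\RR^{2N}$, let $\deg_{\mathbf{u}}$ be the monomial valuation on $\CC(x,y)$ which gives the weights $\mathbf{u}$ to the variables $(y,x)$. Let $\ML_+\subset\ML$ be the dense open set where $i(\lambda,\gamma_j)>0$ for all $j$.

\begin{theorem}\label{thm_monomial}
For every $\mathbf{u}\in\RR^{2N}$, there is $\lambda\in\ML$ such that $\deg_{\mathbf{u}}=v_\lambda$ on $K$. Moreover, every $\lambda\in\ML_+$ arises in this way.
\end{theorem}

\begin{proof}
Fix signs $\epsilon\in\{\pm1\}^N$, and put $\xi_j:=x_j^{\epsilon_j}$ and $t_j:=t_{\gamma_j}=\xi_j+\xi_j^{-1}$. Let $\lambda\in\ML_+$ and $m_j:=i(\lambda,\gamma_j)>0$. Any extension of $v_\lambda$ to $L$ takes the value $\pm m_j$ on $\xi_j$. By Lemma \ref{lem_torus}, there is exactly one extension $\tilde v_\lambda$ with $\tilde v_\lambda(\xi_j)=m_j$ for all $j$.

\emph{Step 1: approximation.} Define $r_{j,l}\in\CC(t_j)$ by $r_{j,0}=t_j$ and $r_{j,l+1}=t_j-r_{j,l}^{-1}$. Then $\xi_j-r_{j,l+1}=(\xi_j-r_{j,l})/(\xi_jr_{j,l})$, and so by induction
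\[ \tilde v_\lambda(\xi_j-r_{j,l})=-(2l+1)m_j\,. \]
Write a given $0\neq h\in L$ as a polynomial in the $\xi_j$ with coefficients in $K$. Let $h_l\in K$ be obtained by replacing each $\xi_j$ with $r_{j,l}$. Then $\tilde v_\lambda(h-h_l)\to-\infty$, locally uniformly in $\lambda\in\ML_+$. Thus $\tilde v_\lambda(h)=v_\lambda(h_l)$ near any given $\lambda$ once $l$ is large. In particular, $\tilde v_\lambda(h)$ is continuous in $\lambda$.

\emph{Step 2: the valuation $\tilde v_\lambda$ is monomial.} We claim that
\begin{equation}\label{eq_bounded}
\tilde v_\lambda(D_jh)\leq\tilde v_\lambda(h)\qquad\text{for all }h\in L\,.
\end{equation}
For $h\in A$, this follows from \eqref{eq_D}, \eqref{eq_bracket} and $\tilde v_\lambda(x_j-x_j^{-1})=m_j$. It extends to $K$ by the quotient rule. Since $D_j$ vanishes on $\CC(x)$, we also have $\tilde v_\lambda(D_jh-D_jh_l)\to-\infty$, and the claim follows.

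Now let $h=\sum_{a\in\Lambda}h_a(x)y^a$ be a finite sum. Each term is obtained from $h$ by applying a polynomial in $D_1,\dots,D_N$ with complex coefficients. Hence \eqref{eq_bounded} gives
\[ \tilde v_\lambda(h)=\max_a\tilde v_\lambda(h_a(x)y^a)\,. \]
The restriction of $v_\lambda$ to $\CC[t_1,\dots,t_N]$ is monomial with weights $m_j$, because the monomials in the $t_j$ belong to the multicurve basis. As $\tilde v_\lambda(\xi_j-t_j)<m_j$, the same holds for $\tilde v_\lambda$ on $\CC[\xi_1,\dots,\xi_N]$. We conclude that $\tilde v_\lambda=\deg_{\mathbf{u}(\lambda)}$ on $L$, for a unique $\mathbf{u}(\lambda)$ in the convex open set
\[ O_\epsilon:=\{\mathbf{u}\in\RR^{2N}\mid \deg_{\mathbf{u}}\xi_j>0\text{ for all }j\}\,. \]

\emph{Step 3: all weights occur.} The map $\ML_+\to O_\epsilon$, $\lambda\mapsto\mathbf{u}(\lambda)$, is continuous by Step 1. It is injective, because $i(\lambda,\gamma)=\deg_{\mathbf{u}(\lambda)}t_\gamma$. By invariance of domain, its image is open.

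Suppose that $\mathbf{u}(\lambda_l)$ converges to some $\mathbf{u}\in\RR^{2N}$. Then $i(\lambda_l,\gamma)$ converges for every curve $\gamma$, so $\lambda_l$ converges to some $\lambda\in\ML$ by (L1). By continuity, $\deg_{\mathbf{u}}=v_\lambda$ on $K$. If $\mathbf{u}\in O_\epsilon$, then $\lambda\in\ML_+$ and $\mathbf{u}=\mathbf{u}(\lambda)$. So the image is also closed in $O_\epsilon$, and is equal to $O_\epsilon$. The same limit argument then proves the first statement on the closure of $O_\epsilon$. These closures cover $\RR^{2N}$ as $\epsilon$ varies.
\end{proof}

\subsection{Poles of the volume form}\label{sec_polar}

By a \emph{divisor over} a function field, we mean a prime divisor $E$ on a normal model, up to the identification of divisors with the same order function $\ord_E$. For a nonzero rational form $\theta$ of top degree, set
\[ a(E,\theta):=1+\ord_E(\theta)\,. \]
Let $K\subset K'$ be a finite extension. For every divisor $E'$ over $K'$, the restriction of $\ord_{E'}$ to $K$ is $e\cdot\ord_E$, for an integer $e\geq1$ and a divisor $E$ over $K$. We say that $E'$ lies above $E$. Every $E$ arises in this way, and the ramification formula gives
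\begin{equation}\label{eq_ramification}
a(E',\theta)=e\cdot a(E,\theta)\,.
\end{equation}
For an invariant volume form $\theta$ on a torus, it is standard that $a(E,\theta)\geq0$, with equality exactly for the toric divisors \cite{GHK}. By Lemma \ref{lem_torus} and \eqref{eq_ramification}, we obtain
\begin{equation}\label{eq_lc}
a(E,\Omega)\geq0\qquad\text{for every divisor $E$ over $K$}\,.
\end{equation}
We call $E$ a \emph{pole} if equality holds. The functions $-\ord_E$ for poles $E$ are, up to positive rational multiples, the restrictions to $K$ of the $\deg_{\mathbf{u}}$ with $0\neq\mathbf{u}\in\QQ^{2N}$.

\begin{corollary}\label{cor_poles}
The poles of $\Omega$ have the following properties.
\begin{itemize}
\item[i)] For every pole $E$, we have $-\ord_E=v_\lambda$ for a nonzero weighted multicurve $\lambda$.
\item[ii)] For every curve $\gamma$, there is a pole $E$ such that $-\ord_E$ is a positive multiple of $v_\gamma$.
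\item[iii)] If $J\in K$ is integral over $A$ and $\ord_E(J)\geq0$ for every pole $E$, then $J\in\CC$.
\end{itemize}
\end{corollary}

\begin{proof}
Part i) follows from Theorem \ref{thm_monomial} and (L1), because $\ord_E$ is nontrivial and integer valued. Part ii) follows from Lemma \ref{lem_valuation}, applied to a pants decomposition with $\gamma_1=\gamma$.

In iii), we have $\deg_{\mathbf{u}}J\leq0$ for rational $\mathbf{u}$, hence for all $\mathbf{u}$. By Theorem \ref{thm_monomial}, $v_\lambda(J)\leq0$ on $\ML_+$, hence on $\ML$. As $J$ is integral, there is $0\neq c\in A$ with $cJ^l\in A$ for all $l\geq0$. These elements satisfy $v_\beta(cJ^l)\leq v_\beta(c)$ for every curve $\beta$, so they lie in a finite-dimensional space by (L3). Therefore $J$ is algebraic over $\CC$.
\end{proof}

\section{Dominant morphisms and curve complexes}\label{sec_curves}

Let $X=X_k(\Sigma)$ and $X'=X_{k'}(\Sigma')$ have the same dimension $2N\geq4$, and let $f:X'\to X$ be a dominant morphism. We use primes for the objects attached to $X'$. Thus $f^\star:A\to A'$ is injective and makes $K'$ a finite extension of $K$. We show in \S\ref{sec_volume} that $f$ respects the volume forms, and construct in \S\ref{sec_map} the induced map on curves.

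\subsection{Pull-back of the volume form}\label{sec_volume}

\begin{lemma}\label{lem_volume}
We have $f^\star\Omega=J\,\Omega'$ with $J\in\CC^\star$. In particular, every divisor over $K'$ lying above a pole of $\Omega$ is a pole of $\Omega'$.
\end{lemma}

\begin{proof}
The equality defines a nonzero element $J\in K'$. Let $E'$ be a prime divisor on the normalization of $X'$, lying above a divisor $E$ over $K$. Then $\ord_E\geq0$ on $A$, so $E$ is not a pole by Corollary \ref{cor_poles} i). By \eqref{eq_ramification} and \eqref{eq_lc}, we get $\ord_{E'}(f^\star\Omega)\geq0$. On the other hand, $\ord_{E'}(\Omega')=0$ by \eqref{eq_codim}. Hence $J$ is regular on the normalization of $X'$, that is, integral over $A'$.

If instead $E'$ is a pole of $\Omega'$, then $\ord_{E'}(J)=a(E',f^\star\Omega)\geq0$, again by \eqref{eq_ramification} and \eqref{eq_lc}. So $J$ is constant by Corollary \ref{cor_poles} iii). The last statement follows from \eqref{eq_ramification}.
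\end{proof}

\subsection{From dominant morphisms to maps of curves}\label{sec_map}

For a curve $\gamma$, let
\[ A_\gamma:=\{a\in A\mid v_\gamma(a)\leq0\} \]
be the subalgebra spanned by the multicurves disjoint from $\gamma$. The next lemma reads equality and disjointness of curves from the transcendence degrees of these subalgebras.

\begin{lemma}\label{lem_trdeg}
The algebra $A_\gamma$ has transcendence degree $2N-1$. For distinct curves $\alpha$ and $\beta$, the transcendence degree of $A_\alpha\cap A_\beta$ is at most $2N-2$, with equality if and only if $\alpha$ and $\beta$ are disjoint.
\end{lemma}

\begin{proof}
The valuation $v_\gamma$ vanishes on $A_\gamma\setminus\{0\}$. So an element $a$ with $v_\gamma(a)>0$ is transcendental over $A_\gamma$, and $A_\gamma$ is algebraically closed in $A$. Intersections of such subalgebras are again algebraically closed in $A$. A strict inclusion between two algebraically closed subalgebras strictly increases the transcendence degree.

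We have $A_\gamma\neq A$. For $\alpha\neq\beta$, there is a curve disjoint from $\alpha$ and meeting $\beta$, so $A_\alpha\cap A_\beta\neq A_\alpha$. This proves the upper bounds $2N-1$ and $2N-2$. They are attained for $A_\gamma$, and for disjoint $\alpha$ and $\beta$, by Corollary \ref{cor_basis} applied to a pants decomposition containing these curves.

Suppose that $\alpha$ and $\beta$ intersect. If they fill $\Sigma$, then $A_\alpha\cap A_\beta=\CC$, and $0<2N-2$. Otherwise, some boundary component of the subsurface which they fill is a curve $\eta$. It is disjoint from $\alpha$ and $\beta$, hence different from $\alpha$, and every curve disjoint from $\alpha$ and $\beta$ is disjoint from $\eta$. Thus $A_\alpha\cap A_\beta\subset A_\alpha\cap A_\eta$. The inclusion is strict, as only the second algebra contains $t_\alpha$. So the transcendence degree is less than $2N-2$.
\end{proof}

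\begin{theorem}\label{thm_curve_map}
For every $\gamma\in\cC(\Sigma)$, there is a unique curve $\sigma_f(\gamma)\in\cC(\Sigma')$ such that
\begin{equation}\label{eq_sigma}
v_{\sigma_f(\gamma)}\circ f^\star=e_\gamma\, v_\gamma\qquad\text{for some }e_\gamma>0\,.
\end{equation}
The map $\sigma_f:\cC(\Sigma)\to\cC(\Sigma')$ is an embedding.
\end{theorem}

\begin{proof}
Take the pole attached to $\gamma$ by Corollary \ref{cor_poles} ii), and a divisor over $K'$ lying above it. By Lemma \ref{lem_volume} and Corollary \ref{cor_poles} i), we obtain a nonzero weighted multicurve $\lambda$ on $\Sigma'$ such that $v_\lambda\circ f^\star$ is a positive multiple of $v_\gamma$. It follows that $f^\star A_\gamma\subset A'_\alpha$ for every component $\alpha$ of $\lambda$. Since $f^\star A_\gamma$ has transcendence degree $2N-1$, at most one curve $\alpha$ has this property by Lemma \ref{lem_trdeg}. This proves existence and uniqueness.

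By \eqref{eq_sigma}, $A_\gamma$ is the preimage of $A'_{\sigma_f(\gamma)}$ under $f^\star$. As $A_\gamma$ determines $\gamma$, the map $\sigma_f$ is injective. Finally, let $\alpha$ and $\beta$ be distinct and disjoint. Then $A'_{\sigma_f(\alpha)}\cap A'_{\sigma_f(\beta)}$ contains $f^\star(A_\alpha\cap A_\beta)$, which has transcendence degree $2N-2$. By Lemma \ref{lem_trdeg}, the curves $\sigma_f(\alpha)$ and $\sigma_f(\beta)$ are disjoint.
\end{proof}

\begin{remark}\label{rem_functorial}
By uniqueness, $\sigma_{f_1\circ f_2}=\sigma_{f_2}\circ\sigma_{f_1}$. If $f$ is induced by a homeomorphism $h$, so that $f^\star t_\gamma=t_{h(\gamma)}$, then $\sigma_f=h$.
\end{remark}

\section{The Jacobian problem for character varieties}\label{sec_jacobian}

We treat in \S\ref{sec_linear} the morphisms which act trivially on curves. Theorems \ref{thm_A} and \ref{thm_B} are reduced to this case in \S\ref{sec_main}.

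\subsection{Morphisms fixing every curve}\label{sec_linear}

\begin{theorem}\label{thm_linear}
Let $f:X_{k'}(\Sigma)\to X_k(\Sigma)$ be a dominant morphism with $\sigma_f=\mathrm{id}$. If $\Sigma$ is the five-holed sphere, assume that $k=k'$. Then $f^\star t_\gamma=\pm t_\gamma$ for every curve $\gamma$, and $f$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $\gamma$ be a curve. By \eqref{eq_sigma}, we have $f^\star t_\gamma\in A'_\beta$ for every curve $\beta$ disjoint from $\gamma$, including $\beta=\gamma$. A multicurve disjoint from all such $\beta$ consists of copies of $\gamma$. Hence
\[ f^\star t_\gamma=P_\gamma(t_\gamma) \]
for a polynomial $P_\gamma$. If $\beta$ meets $\gamma$, then \eqref{eq_sigma} gives $\deg P_\gamma=e_\beta$. Any two curves meet a common third curve, so all the $P_\gamma$ have the same degree $d\geq1$. We first prove that $d=1$. We use the letters $x,y,z,z'$ as in Examples \ref{ex_torus} and \ref{ex_sphere}, and write $P_x,P_y,P_z,P_{z'}$ for the corresponding polynomials.

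\emph{Positive genus.} Since $N\geq2$, there is a one-holed torus in $\Sigma$ whose boundary is a curve. By Corollary \ref{cor_basis}, $x$, $y$ and the trace of this curve are algebraically independent. So $x,y,z$ are algebraically independent. Applying $f^\star$ to \eqref{eq_torus}, we get the polynomial identity
\[ P_z(z)+P_{z'}(xy-z)=P_x(x)P_y(y)\,. \]
Differentiating in $z$ gives $\dot P_z(z)=\dot P_{z'}(xy-z)$, where the dot denotes the derivative. Both sides must be constant, and so $d=1$.

\emph{Genus zero.} Here $n\geq5$. Choose a four-holed sphere in $\Sigma$ as in Example \ref{ex_sphere}, in which $a$ and $c$ are boundary traces of $\Sigma$ and $u$ is the trace of a curve. We take $b$ to be the trace of another curve if $n\geq6$, and a boundary trace of $\Sigma$ if $n=5$. By Corollary \ref{cor_basis}, the functions $x,y,u$, together with $b$ if $n\geq6$, are algebraically independent. Let $F\subset K'$ be the field which they generate.

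Let $s=z+z'$ and $p=zz'$ be the polynomials \eqref{eq_sum} and \eqref{eq_product} on $X'$. As a polynomial in $x$, the discriminant $s^2-4p$ has leading coefficient $y^2-4$, so it is not a square in $F$. Hence $z$ and $z'$ are conjugate over $F$. They are algebraically independent over $\CC$, because the Jacobian of $(s,p)$ with respect to $(x,y)$ is nonzero. Applying $f^\star$ to \eqref{eq_sum} on $X$, we get
\begin{equation}\label{eq_identity}
P_z(z)+P_{z'}(z')=G-P_x(x)P_y(y)\,,
\end{equation}
where $G=f^\star(ac+bu)$ is a polynomial in $b$ and $u$. The right side lies in $F$. Comparing \eqref{eq_identity} with its conjugate, we see that $P_z-P_{z'}$ takes the same value at $z$ and $z'$, and so is constant. Absorbing this constant in $G$, we may replace the left side with $P_z(z)+P_z(z')$.

Assume that $d\geq2$, and compare the coefficients of $(xy)^{d-1}$. On the right, this coefficient is a constant. On the left, $z^j+z'^j$ is a combination of the products $s^{j-2l}p^l$, of degree $2j-2l$ in $(x,y)$. So only $s^d$, $s^{d-1}$ and $s^{d-2}p$ can contribute. The last one does not, since its top part is $(-xy)^{d-2}(x^2+y^2)$. Thus the coefficient on the left is
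\[ C_1(ac+bu)+C_2\,,\qquad C_1\in\CC^\star\,,\quad C_2\in\CC\,. \]
This forces $b=0$, and in particular $n=5$. Then $k=k'$, so $b=0$ on $X$ as well, and $G$ is constant. Now apply the derivation $\partial=\partial/\partial u$, extended from $F$ to $F(z)$. We have $\partial s=0$ and $\partial p\neq0$, so $\partial z'=-\partial z\neq0$. Therefore \eqref{eq_identity} gives $\dot P_z(z)=\dot P_z(z')$. It follows that $\dot P_z$ is constant, contradicting $d\geq2$.

\emph{Signs.} We have shown that $P_\gamma(t)=\varepsilon_\gamma t+\kappa_\gamma$ with $\varepsilon_\gamma\neq0$. Every curve occurs as the curve of $x$ in some one-holed torus or four-holed sphere in $\Sigma$. There, $xy=\pm(z+z')$ up to a polynomial in the boundary traces of the subsurface. Apply $f^\star$ to this relation and expand in the multicurve basis. The coefficient of $y$ gives $\kappa_x=0$, and the coefficient of $z$ gives $\varepsilon_x\varepsilon_y=\varepsilon_z$. Exchanging $y$ and $z$ gives $\varepsilon_x\varepsilon_z=\varepsilon_y$, so $\varepsilon_x^2=1$. Finally, the $t_\gamma$ generate $A'$, and so the injective map $f^\star$ is surjective.
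\end{proof}

\subsection{Dominant morphisms are isomorphisms}\label{sec_main}

\begin{theorem}\label{thm_main}
If $N\geq2$, every dominant endomorphism $f$ of $X_k(\Sigma)$ is an automorphism.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_curve_map}, $\sigma_f$ is an embedding. By Theorem \ref{thm_shackleton} ii), some power $\sigma_f^r$ with $r\geq1$ is induced by a homeomorphism preserving each boundary component. This homeomorphism defines an automorphism $f_0$ of $X_k(\Sigma)$. By Remark \ref{rem_functorial}, Theorem \ref{thm_linear} applies to $f^r\circ f_0^{-1}$. Hence $f^r$ is an automorphism, and so is $f$.
\end{proof}

An \'etale endomorphism of an irreducible variety is dominant, so this proves Theorem \ref{thm_A}.

\begin{theorem}\label{thm_morphisms}
Let $f:X_{k'}(\Sigma')\to X_k(\Sigma)$ be a dominant morphism between character varieties of dimension $2N$. Assume that $N\geq4$, or that $N=3$ and $\Sigma\simeq\Sigma'$. Then $f$ is an isomorphism, and there is a homeomorphism $h:\Sigma\to\Sigma'$ with $f^\star t_\gamma=\pm t_{h(\gamma)}$ for every curve $\gamma$.
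\end{theorem}

\begin{proof}
By Theorems \ref{thm_curve_map} and \ref{thm_shackleton} i), $\sigma_f$ is induced by a homeomorphism $h$. Identifying $\Sigma'$ with $\Sigma$ by $h$, we have $\sigma_f=\mathrm{id}$. Since $N\geq3$, the surface is not a five-holed sphere, and Theorem \ref{thm_linear} applies.
\end{proof}

\section{The Dixmier problem for skein algebras}\label{sec_skein}

In this section, $\Sigma$ is closed of genus $g\geq2$, so that $N\geq3$. We transfer the leading exponent $\nu$ to the skein algebra in \S\ref{sec_leading}, and prove Theorem \ref{thm_C} in \S\ref{sec_dixmier}.

\subsection{Leading terms in skein algebras}\label{sec_leading}

The Kauffman bracket skein algebra is a $\ZZ[q^{\pm1}]$-algebra, and $S_q=S_q(\Sigma)$ denotes its specialization over $\CC$ at $q\in\CC^\star$. We use the following known properties.

\begin{itemize}
\item[(S1)] The skein algebra has a basis $[\alpha]$ indexed by multicurves, and is finitely generated \cite{Bul,PS}. The element $[\alpha]$ is the product of the classes of its components, and
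\[ [\alpha][\beta]=\sum_\eta c_{\alpha\beta}^\eta(q)\,[\eta]\,,\qquad c_{\alpha\beta}^\eta\in\ZZ[q^{\pm1}]\,, \]
where $\eta$ runs over the smoothings of $\alpha\cup\beta$. There is an isomorphism $S_{-1}\simeq A$ sending $[\gamma]$ to $-t_\gamma$ for every curve $\gamma$ \cite{CM,PS}.

\item[(S2)] If $q$ is a root of unity of odd order $r$, then $S_q$ is a finite module over its center $Z$. There is an isomorphism $\Ch:A\to Z$ with $\Ch(t_\gamma)=\pm T_r([\gamma])$ for every curve $\gamma$, where $T_r$ is the polynomial with $T_r(x+x^{-1})=x^r+x^{-r}$. This is proved in \cite{BW,FKL}, using the isomorphism $S_1\simeq S_{-1}$ of \cite{Bar}.
\end{itemize}

Fix a pants decomposition. For $0\neq a=\sum a_\alpha[\alpha]\in S_q$, let $\nu(a)$ be the largest $\nu(\alpha)$ with $a_\alpha\neq0$.

\begin{lemma}\label{lem_skein}
If $q$ is transcendental or a root of unity of odd order, then $S_q$ is a domain and $\nu(ab)=\nu(a)+\nu(b)$ for all nonzero $a,b\in S_q$.
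\end{lemma}

\begin{proof}
Let $\eta$ be a smoothing of $\alpha\cup\beta$. Choose positive weights $\mathbf{u}$ which decrease fast enough. Then $\deg_{\mathbf{u}}=\langle\mathbf{u},\nu(-)\rangle$ on $t_\alpha,t_\beta,t_\eta$, and pairing with $\mathbf{u}$ detects the lexicographic sign of $\nu(\alpha)+\nu(\beta)-\nu(\eta)$. By Theorem \ref{thm_monomial} and \eqref{eq_smoothing}, we get $\nu(\eta)\leq\nu(\alpha)+\nu(\beta)$. Hence $\nu(ab)\leq\nu(a)+\nu(b)$ in $S_q$, with the convention $\nu(0)=-\infty$.

Since $\nu$ is additive on products in $A$, there is a unique multicurve $\eta$ with $\nu(\eta)=\nu(\alpha)+\nu(\beta)$, and $c_{\alpha\beta}^\eta(-1)\neq0$. It suffices to prove that $c_{\alpha\beta}^\eta(q)\neq0$. This is clear if $q$ is transcendental.

Let $q$ have odd order $r$. Every curve has $\nu>0$, so $\Ch(t_\alpha)$ is $\pm[\alpha]^r$ plus terms with smaller $\nu$. Thus $\nu(\Ch(a))=r\,\nu(a)$ for all $0\neq a\in A$. If $c_{\alpha\beta}^\eta(q)$ were zero, we would have $\nu([\alpha]^r[\beta]^r)<r\,\nu(\eta)$, and so $\nu(\Ch(t_\alpha t_\beta))<r\,\nu(t_\alpha t_\beta)$. This is a contradiction.
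\end{proof}

\subsection{Injective endomorphisms of skein algebras}\label{sec_dixmier}

\begin{theorem}\label{thm_skein}
Let $q$ be transcendental or a root of unity of odd order, and let $\varphi$ be an injective $\CC$-algebra endomorphism of $S_q$. Then there is a homeomorphism $h$ of $\Sigma$ such that
\begin{equation}\label{eq_affine}
\varphi([\gamma])\in\CC^\star\,[h(\gamma)]+\CC\qquad\text{for every curve }\gamma\,.
\end{equation}
In particular, $\varphi$ is an automorphism.
\end{theorem}

\begin{proof}
Curves generate $S_q$, so the last statement follows from \eqref{eq_affine}.

\emph{Roots of unity.} Let $q$ have odd order $r$. By (S2) and Lemma \ref{lem_skein}, $S_q$ has a division ring of fractions $Q$, of finite dimension over its center $F=\mathrm{Frac}(Z)$. The map $\varphi$ extends to an embedding $Q\to Q$. The $F$-subalgebra generated by $\varphi(Q)$ is a division algebra containing a copy of $Q$. Its PI degree is therefore at least that of $Q$, and so it equals $Q$. Hence $\varphi(Z)$ is central, that is, $\varphi(Z)\subset Z$.

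Apply Theorem \ref{thm_morphisms} to the injective endomorphism $\varphi|_Z$ of $Z\simeq A$. We obtain a homeomorphism $h$ such that
\begin{equation}\label{eq_chebyshev}
T_r(\varphi([\gamma]))=\pm T_r([h(\gamma)])\qquad\text{for every curve }\gamma\,.
\end{equation}
Let $\beta$ be disjoint from $h(\gamma)$, and use a pants decomposition with $\gamma_1=\beta$. By \eqref{eq_chebyshev} and Lemma \ref{lem_skein}, the first coordinate of $\nu(\varphi([\gamma]))$ is zero. So all multicurves occurring in $\varphi([\gamma])$ are disjoint from $\beta$. As $\beta$ varies, this shows that $\varphi([\gamma])$ is a polynomial in $[h(\gamma)]$. It has degree one by \eqref{eq_chebyshev}.

\emph{Transcendental parameter.} We first find $b_1,\dots,b_{2N}\in S_q$ such that the vectors $\nu(\varphi(b_j))$ are linearly independent. Take the $2N$ curves of Corollary \ref{cor_basis}, and let $V_l$ be the span of the ordered monomials in them with all exponents at most $l$. By Lemma \ref{lem_skein}, $\dim V_l=(l+1)^{2N}$. The space $\varphi(V_l)$ has the same dimension, so $\nu$ takes $(l+1)^{2N}$ distinct values on it. By \eqref{eq_smoothing}, the multicurves occurring in $\varphi(V_l)$ have $\ell=O(l)$. By \eqref{eq_nu}, these values lie in a ball of radius $O(l)$ in $\ZZ^{2N}$. Thus the values of $\nu$ on $\varphi(S_q)$ are not contained in a hyperplane, and the $b_j$ exist.

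Choose a finitely generated $\QQ[q^{\pm1}]$-subalgebra $R\subset\CC$ which contains the coefficients of the $b_j$, the coefficients of the images under $\varphi$ of a finite set of generators from (S1), and the inverses of the leading coefficients of the $\varphi(b_j)$. Then $\varphi$ preserves the skein algebra over $R$. Call a ring homomorphism $\pi:R\to\CC$ \emph{admissible} if $\zeta=\pi(q)$ is a root of unity of odd order. Since $q$ is transcendental, Chevalley's theorem shows that any finite set of nonzero elements of $R$ remains nonzero under some admissible $\pi$.

For admissible $\pi$, let $\varphi_\pi$ be the induced endomorphism of $S_\zeta$. The specializations of the $\varphi(b_j)$ have the same leading exponents as before. Their ordered monomials are linearly independent by Lemma \ref{lem_skein}, so the image of $\varphi_\pi$ has Gelfand--Kirillov dimension at least $2N$. On the other hand, $S_\zeta$ is a domain of Gelfand--Kirillov dimension $2N$ by (S2), and its proper quotients have smaller dimension \cite[Chapter 3]{KL}. Hence $\varphi_\pi$ is injective, and satisfies \eqref{eq_affine} by the first part of the proof.

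Given a curve $\gamma$, choose $\pi$ which kills no nonzero coefficient of $\varphi([\gamma])$. We conclude that $\varphi([\gamma])\in\CC^\star[\sigma(\gamma)]+\CC$ for a curve $\sigma(\gamma)$. Using the same $\pi$ for two given curves, we see that $\sigma$ is injective and preserves disjointness. By Theorem \ref{thm_shackleton} i), it is induced by a homeomorphism.
\end{proof}

\begin{remark}
The proof does not cover roots of unity of even order, or algebraic values of $q$ which are not roots of unity. We make no claim about these values.
\end{remark}

\end{document}
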